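\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ko}{\mathcal{O}}
\newcommand{\kx}{\mathcal{X}}
\newcommand{\ky}{\mathcal{Y}}
\newcommand{\kz}{\mathcal{Z}}
\newcommand{\kw}{\mathcal{W}}
\newcommand{\kg}{\mathcal{G}}
\newcommand{\kd}{\mathcal{D}}
\newcommand{\gm}{\mathfrak{M}}
\newcommand{\Spf}{\operatorname{Spf}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Def}{\operatorname{Def}}

\begin{document}

\title[A global Torelli theorem for general fibres]{A global Torelli theorem for hyperk\"ahler general fibres of formal deformations}
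\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the hyperk\"ahler manifolds that occur as general fibres of formal deformations of projective schemes over $\CC[[t]]$. The special fibre may be arbitrarily singular and no line bundle is assumed to deform, so these manifolds are rigid analytic and usually not algebraic. Each of them has a period, which consists of a nilpotent operator and an isotropic line over the field of Puiseux series.

For every deformation type, we prove that the period determines the manifold up to bimeromorphic equivalence, and we determine exactly which periods occur. For K3 surfaces this is a classification up to isomorphism. It yields a multiplicative uniformization of the maximally degenerate ones.
\end{abstract}

\keywords{Formal deformations, rigid analytic spaces, hyperk\"ahler manifolds, Torelli theorem}
\subjclass[2020]{14J42, 14G22, 14D15, 14C34}

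\maketitle

\section{Introduction}

Let $\kx\to\Spf(\CC[[t]])$ be a formal deformation of a complex projective scheme $X_0$, which may be singular. Its general fibre $\kx_K$ is a proper rigid analytic space over $K:=\CC((t))$. The ample line bundles on $X_0$ need not extend to $\kx$, and $\kx_K$ is often not algebraic. Rigid spaces obtained in this way are said to have \emph{projective reduction}. Li \cite{Li} proposed them as the non-archimedean counterparts of compact K\"ahler manifolds.

For smooth $X_0$, Huybrechts, Macr\`i and Stellari \cite{HMS} constructed the abelian and derived categories of $\kx_K$ directly from $\kx$. They used these categories in \cite{HMS1} to prove that derived equivalences of K3 surfaces preserve orientation. Their guiding idea is that the general fibre of a sufficiently general formal deformation of a K3 surface behaves like a non-projective complex K3 surface.

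The theory of complex K3 surfaces and hyperk\"ahler manifolds rests on two results: the global Torelli theorem and the surjectivity of the period map. In higher dimension they are due to Verbitsky \cite{Ver} and Huybrechts \cite{Huy}. We prove both for general fibres, in all dimensions and with no restriction on the singularities of $X_0$.

\medskip

Let $\bar K$ be the field of Puiseux series and $\bar R$ its valuation ring. By a \emph{rigid hyperk\"ahler manifold} we mean a smooth, proper, geometrically connected rigid space $X$ over a finite extension of $K$ in $\bar K$ which has projective reduction, carries a closed non-degenerate two-form, and satisfies
\[
H^1(X,\ko_X)=0,\qquad \dim H^2(X,\ko_X)=1.
\]
Morphisms are allowed to be defined over finite extensions. Two such manifolds are \emph{bimeromorphic} if some smooth, proper, connected rigid space with projective reduction maps to both by morphisms which are isomorphisms over dense Zariski open subsets.

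In Section \ref{sect:period} we attach to $X$ a lattice $\Lambda_X$, a nilpotent operator $N_X$ on $\Lambda_X\otimes\QQ$, and a line $\ell_X\subset\Lambda_X\otimes\bar K$. They play the roles of the second cohomology with its Beauville--Bogomolov form $q$, the logarithm of the monodromy, and $H^{2,0}$. An ample line bundle on the special fibre of a semistable model of $X$ has a class in $\Lambda_X$. We call such classes \emph{ample}, although they need not come from line bundles on $X$.

A \emph{marking} is an isometry $\eta$ from $\Lambda_X$ to a fixed lattice $\Lambda$. It singles out a connected component $\gm$ of the moduli space of $\Lambda$-marked complex hyperk\"ahler manifolds, the \emph{type} of $(X,\eta)$. The \emph{period} of $(X,\eta)$ is the image of $(N_X,\ell_X)$ under $\eta$.

Consider pairs $(N,\ell)$, where $N\in\mathfrak{so}(\Lambda_\QQ)$ is nilpotent and $\ell\subset\Lambda\otimes\bar K$ is an isotropic line. Choose a generator $a\in\Lambda\otimes\bar R$ of $\ell$ whose constant term $a_0\in\Lambda_\CC$ is non-zero. Let $\kd_\Lambda$ be the set of those pairs for which

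\smallskip
(P1) $\;q(e^{iyN}a_0,\bar a_0)>0$ for all real $y\gg0$;

(P2) $\;$there is $h\in\Lambda$ with $q(h)>0$, $Nh=0$ and $q(h,a_0)=0$.
\smallskip

\noindent Note that (P2) involves only the constant term of $a$.

\begin{thm}\label{thm:main}
Let $\gm$ be a connected component of the moduli space of $\Lambda$-marked complex hyperk\"ahler manifolds.

{\rm i)} The periods of the marked rigid hyperk\"ahler manifolds of type $\gm$ are exactly the elements of $\kd_\Lambda$.

{\rm ii)} Two rigid hyperk\"ahler manifolds are bimeromorphic if and only if they admit markings with the same type and the same period.

{\rm iii)} Two marked rigid hyperk\"ahler manifolds of type $\gm$ with the same period $(N,\ell)$ are isomorphic, as marked manifolds, if and only if they have an ample class in common. This is always the case if $\Lambda\cap\ker(N)\cap\ell^\perp=0$.
\end{thm}

In dimension two the result takes a simpler form. Denote by $v$ the valuation of $\bar K$, by $\mathfrak m$ the maximal ideal of $\bar R$, and by $\mathrm{II}_{r,s}$ the even unimodular lattice of signature $(r,s)$.

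\begin{cor}\label{cor:K3}
Let $\Lambda=\mathrm{II}_{3,19}$ and $\Lambda'=\mathrm{II}_{2,18}$. The isomorphism classes of rigid K3 surfaces with projective reduction are in bijection with $\kd_\Lambda/\mathrm O(\Lambda)$. Those with $N^2\ne0$ are in bijection with the $\mathrm O(\Lambda')$-orbits in
\[
\bigl\{\,x\in\Lambda'\otimes\bar K^*\ \big|\ q(v(x))>0,\ \ x^h\in1+\mathfrak m\text{ for some }h\in\Lambda'\text{ with }q(h)>0\,\bigr\},
\]
where $x\mapsto x^h$ is the character defined by $q(h,-)$.
\end{cor}

The theorem also identifies the general fibres of smooth formal deformations, which are the ones studied in \cite{HMS}, and it provides minimal models in the absence of a polarization.

\begin{cor}\label{cor:good}
Let $X$ be a rigid hyperk\"ahler manifold.

{\rm i)} One has $N_X=0$ if and only if $X$ is bimeromorphic to the general fibre of a formal deformation of a smooth projective hyperk\"ahler variety.

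{\rm ii)} In general, $X$ is bimeromorphic to the general fibre of a formal deformation of a projective semi-log canonical variety with torsion canonical class. This variety can be chosen to be the special fibre of a projective degeneration of hyperk\"ahler varieties of the same deformation type.
\end{cor}

Let us place these results among earlier ones. Holomorphic degenerations of K3 surfaces are described by the theory of Kulikov models and their periods; see Friedman--Scattone \cite{FS} and Alexeev--Engel \cite{AE}. Kontsevich and Soibelman \cite{KS} constructed non-archimedean K3 surfaces from affine structures and introduced their multiplicative periods. In higher dimension there is no comparable description of the special fibres. Projective degenerations were studied by Koll\'ar, Laza, Sacc\`a and Voisin \cite{KLSV}, who proved the projective case of Corollary \ref{cor:good}, and by Soldatenkov \cite{Sol}. For algebraic $X$, the classification is essentially a consequence of the polarized Torelli theorem \cite{Mar} and Borel's extension theorem \cite{Bor}. Both need a polarization of the general fibre.

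Berkovich \cite{Ber} has defined integral cohomology groups for general fibres, and Achinger \cite{Ach} has proved Hodge symmetry for those with projective reduction. We construct $\Lambda_X$ directly and do not use these results.

\medskip

The proof has three ingredients.

\smallskip
(A) $\;$ Every formal deformation is the restriction of a holomorphic family to a formal arc (Proposition \ref{prop:real}). For a rigid hyperk\"ahler manifold, the fibres of this family over a dense open set turn out to be K\"ahler (Proposition \ref{prop:Kahler} and Lemma \ref{lem:prop}). The complex Torelli theorem therefore applies to them.

(B) $\;$ An ample line bundle on $X_0$ always extends as a closed two-form which is almost of type $(1,1)$ on the fibres. This bounds the volumes of graphs, so that fibrewise bimeromorphic maps extend across the special fibre (Lemma \ref{lem:cycles}). Bounding graphs by a cohomology class is the classical method of proving Torelli theorems. Perego \cite{Per} used it to study limits of hyperk\"ahler manifolds.

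(C) $\;$ A minimal model of a projective degeneration is a Poisson scheme. We deform it, together with its singular special fibre, in the twistor direction (Proposition \ref{prop:flow}). Regluing by Hamiltonian vector fields, and the formal twistor deformation of a Poisson scheme, are due to Kaledin and Verbitsky \cite{KV,Kal}. We obtain a convergent deformation, in the presence of $H^2(\ko)$, as the flow of a vector field on the versal Poisson deformation space.

\medskip

We do not treat positive residue characteristic, general fibres without projective reduction, or the classification up to Fourier--Mukai equivalence.

The paper is organized as follows. Section \ref{sect:real} compares formal deformations with holomorphic families. In Section \ref{sect:period} we construct the period and show that it lies in $\kd_\Lambda$. Parts ii) and iii) of Theorem \ref{thm:main} are proved in Section \ref{sect:Torelli}. Part i) and the corollaries are proved in Section \ref{sect:surj}. The Appendix states the known results (H1)--(H4) and (D1)--(D4) to which we refer.

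\bigskip
\noindent{\bf Notation.} We put $R:=\CC[[t]]$ and $R_k:=R/(t^{k+1})$. A \emph{formal deformation} is a flat formal $R$-scheme of finite type with projective special fibre. It is a \emph{model} of its general fibre. To \emph{ramify} means to replace $t$ by a root $t^{1/e}$, which is again called $t$. Hyperk\"ahler manifolds have dimension $2n$, and $q(x):=q(x,x)$. Germs are represented by sufficiently small neighbourhoods. In particular, a cohomology class on the special fibre of a holomorphic family extends to the total space and induces a monodromy invariant class on the other fibres. All these classes are denoted by the same letter.

\section{Realizations of the general fibre}\label{sect:real}

This section sets up the dictionary between general fibres and families of compact complex spaces. No symplectic form is involved yet.

\subsection{Arcs}
An \emph{arc} is a pair $(B,\gamma)$, where $B$ is the germ at $0$ of $\CC\times\CC^m$, with coordinates $(t,u)$, and $\gamma:\ko_B\to R$ is a local homomorphism of $\CC$-algebras with $\gamma(t)=t$. It is \emph{dense} if $\gamma$ is injective. A \emph{refinement} of $(B,\gamma)$ is an arc $(B',\gamma')$ with a holomorphic map $B'\to B$ that preserves $t$ and sends $\gamma'$ to $\gamma$. Any two arcs have a common refinement, namely their fibre product over the $t$-line. Ramifying preserves density, because it is an integral extension of domains. We put $B^*:=B\setminus\{t=0\}$.

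\begin{lem}\label{lem:arcs}
{\rm i)} Let $Z$ be a germ of a complex space with a function $t$, and let $\beta:\ko_Z\to R$ be a local homomorphism with $\beta(t)=t$. Then $\beta$ is the image of an arc $(B,\gamma)$ under a map $B\to Z$ that preserves $t$.

{\rm ii)} Every arc has a dense refinement.

{\rm iii)} If $g\in\ko_B$ and $\gamma(g)\neq0$, there is a refinement on which $g$ is a unit times a power of $t$, and on which $u\equiv\gamma(u)$ modulo $t^2$.
\end{lem}

\begin{proof}
Part i) is P{\l}oski's form \cite{Plo} of Artin's approximation theorem.

For ii), suppose that $\gamma$ is not dense. Its kernel defines an irreducible subgerm $B_1$ of smaller dimension, and $\gamma$ lies in no proper subgerm of $B_1$. By the valuative criterion, $\gamma$ lifts to a projective resolution of $B_1$. At the centre of the lift one has $dt\ne0$, because $\gamma(t)=t$. This gives a refinement of smaller dimension, and we conclude by induction.

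For iii), let $j$ be the order of $\gamma(g)$ and choose $k>\max(j,1)$. Let $u_k$ be the Taylor polynomial of degree $k$ of $\gamma(u)$, and substitute $u=u_k(t)+t^ku'$. The arc lifts, and $g\equiv\gamma(g)$ modulo $t^k$.
\end{proof}

\subsection{Realizations}
A \emph{family} over $B$ is a flat proper holomorphic map $f:\ky\to B$ whose fibre over $0$ is projective. Its fibre over $b$ is denoted by $Y_b$. The base changes of $\ky$ along $\ko_B\to R_k$ are infinitesimal deformations of a projective scheme, hence algebraic by GAGA. They form a formal deformation $\ky_\gamma$. In the same way, a coherent sheaf $F$ on $\ky$ gives a coherent sheaf $F_\gamma$ on $\ky_\gamma$. A \emph{realization} of a formal deformation $\kx$ consists of an arc, a family, and an isomorphism $\kx\simeq\ky_\gamma$. Realizations pull back to refinements.

\begin{prop}\label{prop:real}
{\rm i)} Every formal deformation has a realization.

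{\rm ii)} Let $\ky,\ky'$ be families over the same arc. Every morphism $\ky_\gamma\to\ky'_\gamma$ is induced by a morphism $\ky\to\ky'$ over a refinement, which is unique up to further refinement. The same holds for homomorphisms $F_\gamma\to G_\gamma$, where $F,G$ are coherent on $\ky$ and $G$ is flat over $B$.
\end{prop}

\begin{proof}
By versality (D1), a formal deformation of $X_0$ is induced by a local homomorphism $\ko_{\Def(X_0)}\to R$. Apply Lemma \ref{lem:arcs} i) to $\CC\times\Def(X_0)$.

In ii), the morphisms are represented by a complex space $Z\to B$, by (D2). The given morphism is a lift of $\gamma$ to $Z$, and Lemma \ref{lem:arcs} i) applies. For uniqueness, apply it to the subspace of $B$ on which two sections of $Z$ agree.
\end{proof}

Thus finite diagrams of formal deformations can be realized over one arc, and any two realizations become isomorphic over a common refinement.

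\subsection{Coherent sheaves on the general fibre}
As in \cite{HMS}, we view the category of coherent sheaves on the general fibre of $\ky_\gamma$ as the quotient of the category of coherent sheaves on $\ky_\gamma$ by the $t$-torsion sheaves. Write $F_K$ for the image of $F_\gamma$.

\begin{prop}\label{prop:coh}
Assume that $\gamma$ is dense. Then $F\mapsto F_K$ is exact and commutes with higher direct images under morphisms of families. Moreover, $F_K=0$ if and only if $F$ is killed by a non-zero element of $\ko_B$.
\end{prop}

\begin{proof}
Each assertion involves finitely many sheaves: the terms of a short exact sequence, or a sheaf and its higher direct images. They are flat over $\{g\ne0\}$ for some non-zero $g\in\ko_B$. Over this open set, exactness and direct images are preserved by any base change.

By Hironaka's flattening theorem \cite{Hir}, the strict transforms of the sheaves are flat over a projective modification of $B$. The dense arc lifts to this modification. By Lemma \ref{lem:arcs} i) and iii), we obtain a refinement on which $g$ is a unit times a power of $t$, and on which all the sheaves are flat modulo their $t$-torsion. By base change and GAGA, the first two assertions then hold over $R_k$, up to kernels and cokernels killed by a power of $t$ independent of $k$. They follow by passing to the limit, using the theorem on formal functions.

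If $F$ is killed by a non-zero function, then $F_K=0$ by density. Conversely, suppose $F_K=0$. On the refinement, the flat quotient of $F$ by its $t$-torsion induces an $R$-flat torsion sheaf on $\ky_\gamma$, so it vanishes by Nakayama's lemma. Thus $F$ vanishes on some fibre over $\{g\ne0\}$. The image of its support in this connected set is open by flatness and closed by properness, hence empty. So a power of $g$ kills $F$.
\end{proof}

\begin{cor}\label{cor:transfer}
Each of the following properties holds for general fibres if and only if, after refinement, it holds for all fibres over $B^*$:

{\rm i)} being smooth, or having given numbers $\dim H^i(\ko)$;

{\rm ii)} for a two-form or a bivector on a smooth space, being non-degenerate;

{\rm iii)} for a morphism $p$ of smooth connected spaces of the same dimension, being bimeromorphic, or being an isomorphism.
\end{cor}

\begin{proof}
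Pass to a dense refinement. Each property is expressed by the vanishing of coherent sheaves or by the ranks of direct images. In iii), $p$ is bimeromorphic if and only if $\ko\to p_*\ko$ is an isomorphism, and it is an isomorphism if and only if in addition $\Omega_p=0$. Now use Proposition \ref{prop:coh}, generic base change, and Lemma \ref{lem:arcs} iii).
\end{proof}

Any morphism of general fibres extends to models after an admissible blow-up, and such a blow-up keeps the special fibre projective. Hence, if $X=\kx_K$ is smooth, \emph{the smooth family $\ky|_{B^*}\to B^*$, taken up to refinement, depends functorially on $X$ alone}. A realization of any model which is smooth over $B^*$ will be called a realization of $X$.

\section{The period of the general fibre}\label{sect:period}

We first prove two lemmas on holomorphic families. We then show that realizations of rigid hyperk\"ahler manifolds have K\"ahler fibres, and use these fibres to define the period.

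\subsection{Taming forms}
Fix a small $\epsilon>0$. Call a real alternating form $\omega$ on a complex vector space \emph{tame} if $\omega^{1,1}$ is positive and
\[
|\omega(v,w)-\omega^{1,1}(v,w)|<\epsilon|v||w|\qquad\text{for }v,w\ne0,
\]
where the norm is defined by $\omega^{1,1}$. Tameness is an open condition, and it passes to complex subspaces and to direct sums. We choose $\epsilon$, depending only on $n$, so that $\omega^{2n}$ is positive on every complex subspace of dimension $2n$. A \emph{taming form} for a holomorphic map $f$ of manifolds is a closed real two-form on the source which is tame on $\ker(df)$ at every point.

\begin{lem}\label{lem:tame}
Let $\ky\to B$ be a family and $h$ the class of an ample line bundle on its special fibre $X_0$. Then the regular locus of $\ky$ carries a taming form of class $h$.
\end{lem}

\begin{proof}
We may assume that the line bundle embeds $X_0$ in $\PP^M$. Extend the embedding locally to holomorphic maps $F_i$ on open subsets of $\ky$. Embed $\PP^M$ in a Euclidean space, patch the $F_i$ by a partition of unity, and retract to $\PP^M$. This gives a smooth map $F$ near $X_0$.

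The $F_i$ agree modulo the maximal ideal of $\ko_B$. Hence $F$ and $F_i$, as well as their differentials on the Zariski tangent spaces of $Y_b$, differ by $O(|b|)$. As $(F_i,f)$ is a local embedding, $dF_i$ is uniformly injective on these spaces. So the pull-back of the Fubini--Study form by $F$ is a taming form for small $b$.
\end{proof}

\begin{lem}\label{lem:cycles}
Let $\ky,\ky'$ be complex manifolds, proper and flat over a connected manifold $U$, both with taming forms. Assume that $Y_b$ and $Y'_b$ are bimeromorphic hyperk\"ahler manifolds for all $b$ in a non-meagre subset of $U$. Then there exist an irreducible component $C$ of the space of $2n$-cycles in the fibres of $\ky\times_U\ky'\to U$ and a nowhere dense closed analytic subset $D\subset U$ such that $C\to U$ is proper and surjective and, over $U\setminus D$, it is finite \'etale and parametrizes graphs of bimeromorphic maps.

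If the given maps are isomorphisms, or induce a given isomorphism of the local systems $H^2(-,\ZZ)$ over the locus of smooth fibres, the same can be required of the maps parametrized by $C$ over $U\setminus D$.
\end{lem}

\begin{proof}
We use the basic properties of cycle spaces, for which see \cite{BM}. Let $\omega$ be the sum of the two taming forms on $\ky\times\ky'$. As it is closed, $\int_G\omega^{2n}$ is locally constant in the cycle $G$. Over a compact subset of $U$, the form $\omega^{2n}$ dominates a fixed multiple of a Hermitian volume form on all vertical $2n$-planes, since these planes form a compact set. By Bishop's theorem, every irreducible component of the cycle space is therefore proper over $U$.

There are countably many components. By Baire's and Remmert's theorems, one of them, say $C$, surjects onto $U$ and contains one of the given graphs. Being reduced and irreducible is a Zariski open condition on cycles, and the degrees over the two factors are constant where the fibres are smooth. So graphs of bimeromorphic maps form a dense Zariski open subset of $C$. There are only countably many bimeromorphic maps between two hyperk\"ahler manifolds, by (H2), whence $\dim C=\dim U$. The locus in $C$ of cycles that are not such graphs, or at which $C\to U$ is not \'etale, has smaller dimension. Let $D$ be its image.

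Finally, being the graph of an isomorphism is Zariski open, because it means that both projections are finite. The action of a cycle on cohomology is locally constant.
\end{proof}

\begin{lem}\label{lem:prop}
Let $\ky\to U$ be a proper submersion onto a simply connected manifold, with a relative holomorphic symplectic form $\sigma$ and a taming form. Suppose that one fibre is hyperk\"ahler and lies in $\gm$ for some marking. Then, with the transported marking, the fibres over a dense open subset of $U$ lie in $\gm$, and so do all K\"ahler fibres.
\end{lem}

\begin{proof}
One has $\int\sigma_b^{2n}=0$ and $\int(\sigma_b+\bar\sigma_b)^{2n}>0$. The Fujiki relation (H1) is topological, so $q(\sigma_b)=0$ and $q(\sigma_b,\bar\sigma_b)\ne0$ for all $b$. By connectedness, $b\mapsto[\sigma_b]$ maps $U$ to the period domain.

Let $A\subset U$ be the non-empty open set of points whose marked fibre lies in $\gm$, and let $b_0\in\bar A$. By (H2), over a connected neighbourhood $V$ of $b_0$ there is a family $\kz$ of marked manifolds in $\gm$ with the same periods as $\ky$. After shrinking $V$, a K\"ahler form on $Z_{b_0}$ and a smooth trivialization give a taming form on $\kz$. For $b\in A\cap V$, the manifolds $Y_b$ and $Z_b$ are bimeromorphic by (H2). By Lemma \ref{lem:cycles}, this is then true for all $b\in V\setminus D$.

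For such $b$, the manifold $Y_b$ is bimeromorphic to a K\"ahler manifold. The $(1,1)$-part of the taming form is a $\partial\bar\partial$-closed Hermitian metric on it. By a theorem of Chiose \cite{Chi}, these two properties imply that $Y_b$ is K\"ahler. Since $V\setminus D$ is connected and meets $A$, it is contained in $A$. Hence $\bar A$ is open, and so $\bar A=U$. The last assertion follows because being K\"ahler is an open condition.
\end{proof}

\subsection{K\"ahler fibres}\label{subsec:ss}
Let $X$ be a rigid hyperk\"ahler manifold. After ramifying, it has a semistable model $\kx$ by (D4). Multiply the symplectic form by a power of $t$ so that it becomes a section $\tau$ of $\Omega^2_{\kx/R}(\log X_0)$ with $\tau|_{X_0}\ne0$.

Choose a realization $f:\ky\to B$ of $\kx$. By Lemma \ref{lem:arcs} iii), we may assume that modulo $t^2$ it is the product of $\kx$ with the $u$-space. Then $\ky$ is smooth, and locally $f=(x_1\cdots x_k,u)$. By Proposition \ref{prop:real} and Corollary \ref{cor:transfer}, we may further assume that $\tau$ comes from a closed relative logarithmic two-form on $\ky$, and that for $b\in B^*$ the fibre $(Y_b,\tau_b)$ is a connected symplectic manifold with $h^1(\ko)=0$ and $h^2(\ko)=1$. We call this a \emph{semistable realization}. These properties are preserved by refinement.

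Let $L$ be a very ample line bundle on $X_0$, with class $h$. By (D3), there is a class $\delta\in H^2(X_0,\RR)$ which generates the free module $R^2f_*\ko_\ky$. We write $Y_t$ for the fibres over the disc $u=0$.

\begin{prop}\label{prop:Kahler}
There is a holomorphic function $\phi(t)$ with $\phi(0)=0$ such that, for all small $t\neq0$ with $\phi(t)\in\RR$, the fibre $Y_t$ has a K\"ahler form $\kappa_t$ of class $h+\phi(t)\delta$. These forms are bounded below by a fixed Hermitian metric on $\ky$.
\end{prop}

\begin{proof}
We work on the restriction of $\ky$ to the disc $u=0$, with a finite open cover of a neighbourhood of $X_0$. The cover will be refined and shrunk when necessary.

Lift the transition functions of $L$ to holomorphic units $G_{ij}$. Then $G_{ij}G_{jk}G_{ki}=\exp(2\pi i\,tc_{ijk})$ for a holomorphic cocycle $c$. The class of $c$ is a multiple of $\delta$ by a function of $t$. After multiplying the $G_{ij}$ by units congruent to $1$ modulo $t$, we therefore have
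\begin{equation}\label{eq:G}
G_{ij}G_{jk}G_{ki}=\exp(2\pi i\,\phi(t)\delta_{ijk}),\qquad\phi(0)=0,
\end{equation}
where $(\delta_{ijk})$ is a real constant cocycle representing $\delta$.

Lift the local expressions of a basis of $H^0(X_0,L)$ to holomorphic functions $S_{\nu,i}$, so that $S_{\nu,i}\equiv G_{ij}S_{\nu,j}$ modulo $t$. Put
\[
\psi_i:=\log\sum_\nu|S_{\nu,i}|^2,\qquad e_{ij}:=\psi_i-\psi_j-\log|G_{ij}|^2.
\]
Then $e_{ij}\in t\,\mathcal C^\infty+\bar t\,\mathcal C^\infty$. If $\phi(t)$ is real, $(e_{ij})$ is a cocycle on $Y_t$ by \eqref{eq:G}. For a partition of unity $(\rho_k)$, the functions $\psi'_i:=\psi_i-\sum_k\rho_ke_{ik}$ then satisfy $\psi'_i-\psi'_j=\log|G_{ij}|^2$ on $Y_t$. So the forms $\frac{i}{2\pi}\partial\bar\partial\psi'_i$ glue to a closed $(1,1)$-form $\kappa_t$.

As $L$ is very ample, the forms $i\partial\bar\partial\psi_i$ are uniformly positive on the fibres near $X_0$. The correction terms are $O(|t|)$, since $t$ is constant on $Y_t$. This gives the lower bound. The class of $\kappa_t$ is represented by the \v Cech coboundary of $\frac1{2\pi}\arg G_{ij}$. By \eqref{eq:G} it is $h+\phi(t)\delta$, up to a sign which we absorb in $\phi$.
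\end{proof}

The function $\phi$ is either zero or open. Hence there are arbitrarily small $t\ne0$ to which the proposition applies. The corresponding fibres are hyperk\"ahler by (H1).

\subsection{The period}
Keep the semistable realization. Let $\widetilde B$ be the universal cover of $B^*$, with coordinates $(z,u)$, where $t=e^{2\pi iz}$. Define $\Lambda_X$ as the group of sections of $R^2f_*\ZZ$ over $\widetilde B$.

By Lemma \ref{lem:tame}, Lemma \ref{lem:prop} and Proposition \ref{prop:Kahler}, the fibres over a dense open subset of $\widetilde B$ are hyperk\"ahler. All K\"ahler fibres induce the same form $q$ on $\Lambda_X$, so $q$ is monodromy invariant. A marking of $\Lambda_X$ places them all in one component $\gm$, which is by definition the \emph{type}. Since every refinement again has K\"ahler fibres, these notions depend only on $X$.

The monodromy of a semistable family over a disc is unipotent, and its relative logarithmic de Rham cohomology is Deligne's canonical extension \cite{Ste}. No K\"ahler hypothesis is needed for this. Write the monodromy as $e^N$, so that $[\tau](z+1,u)=e^N[\tau](z,u)$. The function
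\[
\mathbf a:=e^{-zN}[\tau]:B^*\to\Lambda_X\otimes\CC
\]
then extends holomorphically over each disc $u=\mathrm{const}$. Its Laurent coefficients in $t$ of negative degree vanish, so $\mathbf a$ is holomorphic on $B$.

\begin{prop}\label{prop:nec}
Put $a_0:=\mathbf a(0)$. Then $q(\mathbf a)=0$, and $(N,a_0)$ satisfies {\rm (P1)} and {\rm (P2)}, with $h$ as above. In particular $a_0\neq0$. Moreover, $q(\tau_t,\bar\tau_t)$ is bounded below by a positive constant as $t\to0$, and $\tau^n|_{X_0}\ne0$.
\end{prop}

\begin{proof}
The first assertion follows from $q(\tau_b)=0$. The classes $h$ and $\delta$ are killed by $N$. For $t$ as in Proposition \ref{prop:Kahler}, we thus have
\[
q(h+\phi(t)\delta,\mathbf a(t,0))=q(\kappa_t,\tau_t)=0,\qquad q(h+\phi(t)\delta)>0.
\]
In the limit, $q(h,a_0)=0$ and $q(h)\geq0$. Since $\int h^{2n}>0$, the Fujiki relation gives $q(h)>0$. This proves (P2).

For the same values of $t$, the Fujiki relation yields
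\[
(2n-1)\int_{Y_t}\tau_t\,\bar\tau_t\,\kappa_t^{2n-2}=c\,q(\kappa_t)^{n-1}q(\tau_t,\bar\tau_t).
\]
The integrand is non-negative. It is uniformly positive near a smooth point of $X_0$ at which $\tau$ does not vanish. Hence $q(\tau_t,\bar\tau_t)$ is bounded below by a positive constant along a sequence $t\to0$. On the other hand, with the real polynomial $Q(y):=q(e^{iyN}a_0,\bar a_0)$, we have
\[
q(\tau_t,\bar\tau_t)=q\bigl(e^{(z-\bar z)N}\mathbf a(t,0),\overline{\mathbf a(t,0)}\bigr)=Q(2\,\mathrm{Im}\,z)+o(1)
\]
as $t\to0$. So $Q$ has positive leading coefficient. This proves (P1) and the lower bound.

If $\tau^n$ were divisible by $t$ as a logarithmic form, then $\int_{Y_t}(\tau_t\bar\tau_t)^n$ would be $O(|t|^2\,|\log|t||^{2n})$. But this integral is a positive multiple of $q(\tau_t,\bar\tau_t)^n$.
\end{proof}

\begin{definition}
The \emph{period vector} of $\tau$ is $a:=\gamma(\mathbf a)\in\Lambda_X\otimes R$, and $\ell_X:=\bar K\cdot a$. We put $N_X:=N$. If the parameter in use is the root $t^{1/e}=e^{2\pi iz/e}$ of the original one, we divide $N$ by $e$. In this way $zN_X$ and $\ell_X$ are unchanged by ramification.
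\end{definition}

\begin{remark}\label{rem:compute}
The line $\ell_X$ can be computed on any realization of $X$. Suppose that its fibres have symplectic forms whose classes are proportional to $e^{zN}\mathbf a'(b)$, where $\mathbf a'$ is holomorphic on $B$ and $\gamma(\mathbf a')\ne0$. On a common refinement with a semistable realization, $\mathbf a$ and $\mathbf a'$ are proportional at every point with K\"ahler fibre. So $\mathbf a\wedge\mathbf a'=0$, and $\gamma(\mathbf a')$ spans $\ell_X$. In particular, $\ell_X$ is independent of all choices. By Proposition \ref{prop:nec}, every period lies in $\kd_\Lambda$.
\end{remark}

\section{The Torelli theorem for the general fibre}\label{sect:Torelli}

We now prove parts ii) and iii) of Theorem \ref{thm:main}.

\subsection{Bimeromorphic general fibres}\label{subsec:bim}
Suppose first that $X$ and $X'$ are bimeromorphic, through morphisms $p:W\to X$ and $p':W\to X'$. Realize this diagram, together with semistable models of $X$ and $X'$, over one arc. By Corollary \ref{cor:transfer}, we may assume that $p$ and $p'$ are bimeromorphic on all fibres over $B^*$. Then $g:=p'_*p^*$ is a morphism of local systems. At a point where both fibres are K\"ahler, it is a Hodge isometry which respects components of the moduli space, by (H2). Hence, for a marking $\eta$ of $X$, the marking $\eta\circ g^{-1}$ of $X'$ has the same type and the same period.

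Conversely, let $(X,\eta)$ and $(X',\eta')$ have the same type and period. Choose semistable realizations $\ky,\ky'$ over the same \emph{dense} arc $(B,\gamma)$. The markings identify the two local systems on $B^*$. The holomorphic function $\mathbf a\wedge\mathbf a'$ is killed by $\gamma$, so it is zero. Thus $Y_b$ and $Y'_b$ have the same period for all $b\in\widetilde B$. Over a dense open subset both lie in $\gm$, and there they are bimeromorphic by (H2).

By Lemma \ref{lem:tame}, we can apply Lemma \ref{lem:cycles} over the whole of $B$, including $t=0$. Let $C$ and $D$ be as in that lemma. Since $C$ is proper over $B$, the union $\kg_0$ of its cycles is a closed analytic subset of $\ky\times_B\ky'$. By density, $\gamma$ does not lie in $D$. After refining we may therefore assume $D\subset\{t=0\}$, and after ramifying, the covering $C$ of $B^*$ has a section. Pass once more to a dense refinement. The graphs given by the section form an irreducible component of the pull-back of $\kg_0$ over $B^*$. Their closure $\kg\subset\ky\times_B\ky'$ is thus analytic.

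Let $\kw\to\kg$ be a projective resolution. Outside a nowhere dense analytic subset of $B$, its fibres are smooth, connected, and map bimeromorphically to $Y_b$ and $Y'_b$. By flattening and Lemma \ref{lem:arcs}, as in the proof of Proposition \ref{prop:coh}, we may assume that this holds over all of $B^*$ and that $\kw$ is flat over $B$. Its special fibre is projective over $X_0\times X'_0$, so $\kw$ is a family. By Corollary \ref{cor:transfer}, the general fibre of $\kw_\gamma$ is smooth and connected, and it maps bimeromorphically to $X$ and $X'$. This proves Theorem \ref{thm:main} ii).

\begin{remark}\label{rem:iso}
Suppose that, in the dense realization chosen above, $Y_b$ and $Y'_b$ are isomorphic hyperk\"ahler manifolds for a non-meagre set of $b$. The last part of Lemma \ref{lem:cycles} and the same argument, with $\kw=\kg$, show that $X\simeq X'$. If the isomorphisms of the fibres respect the markings, so does this one.
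\end{remark}

\subsection{Isomorphic general fibres}
Isomorphic marked manifolds have the same ample classes. Conversely, assume that $(X,\eta)$ and $(X',\eta')$ have the same type and period and a common ample class $h$. In Section \ref{subsec:bim}, use semistable models on which $h$ is represented by ample line bundles. Then $\ky$ and $\ky'$ both have taming forms of class $h$.

Let $b$ be a point at which both fibres are K\"ahler, and let $h_b$ be the $(1,1)$-part of $h$, which is the same for both. By tameness, $h_b$ has positive degree on every curve in $Y_b$ or $Y_b'$, and $\int h_b\kappa^{2n-1}>0$ for every K\"ahler class $\kappa$ on either of them. Furthermore,
\[
q(h_b)=q(h)-\frac{2\,|q(h,\mathbf a(b))|^2}{q(\tau_b,\bar\tau_b)}.
\]
By Proposition \ref{prop:nec}, the right hand side tends to $q(h)>0$ along the disc $u=0$. So it is positive on a non-empty open subset of $B^*$. There $h_b$ is a K\"ahler class on both fibres, by (H3), and the marked fibres are isomorphic by (H2). Remark \ref{rem:iso} gives $(X,\eta)\simeq(X',\eta')$.

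Finally, assume instead that $\Lambda\cap\ker(N)\cap\ell^\perp=0$. If $x\in\Lambda$ is orthogonal to $e^{zN}\mathbf a$ on all of $\widetilde B$, then $q(N^kx,\mathbf a)=0$ for all $k\geq0$. If $x\neq0$, the last non-zero vector $N^kx$ lies in $\ker(N)\cap\ell^\perp$, a contradiction. Hence very general fibres have no non-zero integral $(1,1)$-classes. By (H2) they are isomorphic as marked manifolds, and Remark \ref{rem:iso} applies again. This proves Theorem \ref{thm:main} iii).

\section{Surjectivity of the period map}\label{sect:surj}

We first realize the polarized periods by projective varieties. We then equip their minimal models with Poisson structures and deform these models so that the polarization is lost.

\subsection{Polarized periods}

\begin{prop}\label{prop:pol}
Let $(N,\ell)\in\kd_\Lambda$ and assume that there is $h\in\Lambda\cap\ker(N)\cap\ell^\perp$ with $q(h)>0$. Then $(N,\ell)$ is the period of a marked projective hyperk\"ahler variety of type $\gm$ over a finite extension of $K$, on which $h$ is the class of a line bundle.
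\end{prop}

\begin{proof}
After ramifying, $e^N\in\mathrm O(\Lambda)$ and $a\in\Lambda\otimes R$. By Lemma \ref{lem:arcs}, there are a dense arc and a holomorphic function $\mathbf a=a_0+t\,\mathbf w$ on $B$ with $\gamma(\mathbf a)=a$ and $q(\mathbf a)=q(\mathbf a,h)=0$. By (P1), the map $p:=[e^{zN}\mathbf a]$ sends $\widetilde B$ to the period domain.

Let $P\subset\Lambda$ be the lattice of classes orthogonal to all values of $p$. It contains $h$, and $h^\perp\cap P$ is negative definite. The unipotent isometry $e^N$ preserves $P$ and fixes $h$, so it is trivial on $P$. Choose a very general $b\in\widetilde B$ and a marked manifold $Y$ in $\gm$ with period $p(b)$. Its N\'eron--Severi group is $P$. By (H3), $Y$ is projective. Let $H\in P$ be a primitive ample class.

We use the notation of (H4). After ramifying, $e^N$ lies in a torsion free subgroup of finite index in $\Gamma$. Then $p$ descends to $B^*\to\Omega_H/\Gamma$. By Borel's theorem \cite{Bor}, it extends to a map from $B$ to the Baily--Borel compactification. Let $M_1$ be the Zariski closure of the image. It meets the moduli space $M$ and, by density, $\gamma$ maps $\Spec(K)$ to its generic point.

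There are a generically finite projective morphism $M_2\to M_1$ and a flat projective family over $M_2$ whose restriction to a dense open subset is a family of polarized hyperk\"ahler varieties with the given map to $M$. We can arrange that all line bundles on the geometric generic fibre extend to the family. For this, embed that fibre in a product of projective spaces by very ample generators of its Picard group, and take $M_2$ to map to the Hilbert scheme.

After ramifying, $\gamma$ lifts to an $R$-point of $M_2$. By Lemma \ref{lem:arcs}, after refining we get a map $B\to M_2$ over $M_1$ which sends $B^*$ into the above open subset. Let $\ky\to B$ be the induced projective family. Choose a marking of type $\gm$ over $\widetilde B$ which sends the polarization to $H$. The period map agrees pointwise with $p$ modulo $\Gamma$. As $\Gamma$ is countable, we can change the marking so that it equals $p$.

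Let $T$ be the monodromy. For every $k$, the isometry $T^ke^{-kN}$ fixes $H$ and all values of $p$, so these isometries lie in a finite group. Two of them coincide, whence $T^k=e^{kN}$ for some $k>0$. By Remark \ref{rem:compute}, the general fibre of $\ky_\gamma$ has period $(N,\ell)$. A very general point of $B$ maps to a very general point of $M_2$. Therefore $h$, which is of type $(1,1)$ on all fibres, is the class of one of the line bundles on the family.
\end{proof}

\subsection{Poisson models}

\begin{prop}\label{prop:Poisson}
Let $X$ be a projective hyperk\"ahler variety over $K$ with a line bundle $L$. Let $a\in\Lambda_X\otimes R$ be a generator of $\ell_X$ with $a_0\ne0$. After ramifying, $X$ extends to a flat projective $R$-scheme $\kx$ such that

{\rm i)} the special fibre $X_0$ is semi-log canonical with torsion canonical class;

{\rm ii)} a positive power of $L$ extends to a line bundle on $\kx$;

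{\rm iii)} the inverse of the symplectic form with period vector $a$ extends to an $R$-linear Poisson structure on $\kx$.
\end{prop}

\begin{proof}
Take the $\QQ$-factorial model given by (D4). It satisfies i) and ii). After ramifying again, it is dominated by a semistable model $\kx'$. This base change preserves i), ii), normality, and the fact that $(\kx,X_0)$ is log canonical with $K_\kx\sim_\QQ0$.

Let $\tau$ be the logarithmic form on $\kx'$ chosen in Section \ref{subsec:ss}. By Proposition \ref{prop:nec}, its period vector has non-zero constant term. After multiplying $\tau$ by a unit of $R$, this vector is $a$.

The morphism $\kx'\to\kx$ is an isomorphism over the generic points of $X_0$, so $\tau$ is regular there. The divisor of $\tau^n$ on $\kx$ is vertical, effective and $\QQ$-linearly trivial. Hence it equals $kX_0$ for some $k\geq0$. Since $(\kx,X_0)$ is log canonical, $t^{-k}\tau^n$ is a logarithmic form on $\kx'$. The last assertion of Proposition \ref{prop:nec} forces $k=0$.

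Thus $\tau$ is a relative symplectic form on the locus where $\kx$ is smooth over $R$. The complement of this locus has codimension at least two. As $\kx$ is normal, the Poisson bracket extends.
\end{proof}

\subsection{The twistor flow}

\begin{prop}\label{prop:flow}
Let $\ky\to B$ be a family with a relative Poisson structure, whose fibres over $B^*$ are symplectic manifolds $(Y_b,\sigma_b)$. Assume that its special fibre $X_0$ is semi-log canonical with $\dim H^2(X_0,\ko)=1$. Let $h,\delta\in H^2(X_0,\CC)$, where $\delta$ has non-zero image in $H^2(X_0,\ko)$.

Then $\ky$ extends to a family with a relative Poisson structure over $B\times(\CC,0)$, with new coordinate $s$, whose fibres over $t\ne0$ are symplectic manifolds and satisfy
\begin{equation}\label{eq:flow}
[\sigma_{b,s}]=[\sigma_b]+s\,h-r(b,s)\,\delta.
\end{equation}
Here $r$ is holomorphic on $B\times(\CC,0)$ and $r(b,0)=0$.
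\end{prop}

\begin{proof}
By (D2), the bivectors $\Omega^2\to\ko$ on base changes of the versal deformation of $X_0$ are represented by a complex space over $\Def(X_0)$. The Jacobi identity is the vanishing of a homomorphism $\Omega^3\to\ko$, so it defines a closed subspace. Let $S$ be the germ of this subspace at the Poisson structure of $X_0$, and let $g:\kz\to S$ be the resulting Poisson deformation. It inherits the lifting property in (D1): one first lifts a map to $\Def(X_0)$, and the Poisson structure then gives the lift to $S$. In particular, $\ky$ is induced by a map $\mu:B\to S$.

By (D3), $R^2g_*\ko_\kz$ is free and generated by $\delta$. Hence $h-\phi\delta$ maps to zero in it, for a unique $\phi\in\ko_S$. On a suitable open cover of a neighbourhood of $X_0$, there are thus holomorphic functions $f_{ij}$ with
\begin{equation}\label{eq:f}
f_{ij}+f_{jk}+f_{ki}=h_{ijk}-\phi\,\delta_{ijk}.
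\end{equation}
The right hand side is locally a function on $S$. So the Hamiltonian vector fields $\{f_{ij},-\}$ form a cocycle of Poisson derivations. Let $S[\varepsilon]:=S\times\Spec(\CC[\varepsilon]/\varepsilon^2)$. Regluing the trivial extension of $\kz$ by the automorphisms $1+\varepsilon\{f_{ij},-\}$, we get a Poisson deformation over $S[\varepsilon]$. By the lifting property it is induced by a map $S[\varepsilon]\to S$ extending the identity, that is, by a vector field $\theta$ on $S$.

By construction, $\theta$ has local lifts $\theta_i$ to $\kz$ which preserve the Poisson structure and satisfy $\theta_i-\theta_j=\pm\{f_{ij},-\}$. A vector field on a germ of a complex space has a local flow: lift it to a smooth ambient germ, where its flow preserves the defining ideal. Let $\Phi_s$ be the flow of $\theta$, and pull back $\kz$ along $(b,s)\mapsto\Phi_s(\mu(b))$.

Finitely many domains of the $\theta_i$ cover $X_0$. Their flows show that, for all small $(b,s)$, the fibre over $(b,s)$ is locally isomorphic to $Y_b$ as a Poisson space. For $t\ne0$ it is therefore a symplectic manifold.

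The Gauss--Manin derivative of $[\sigma_{b,s}]$ with respect to $s$ is represented by the \v Cech--de Rham cocycle consisting of the Lie derivatives $\mathcal L_{\theta_i}\sigma=0$ and the contractions $\iota_{\theta_i-\theta_j}\sigma=\pm df_{ij}$. By \eqref{eq:f}, its class is $\pm(h-\phi\delta)$. The sign depends only on conventions, and we make it positive by changing the sign of $\theta$ if necessary. Integration gives \eqref{eq:flow}, with $r(b,s)=\int_0^s\phi(\Phi_w(\mu(b)))\,dw$.
\end{proof}

\subsection{Arbitrary periods}

\begin{proof}[Proof of Theorem \ref{thm:main} {\rm i)}]
By Remark \ref{rem:compute}, it remains to realize a given $(N,\ell)\in\kd_\Lambda$. After ramifying, $a\in\Lambda\otimes R$. Let $h$ be as in (P2).

By (P1) and (P2), $e^{zN}a_0$ is a nilpotent orbit of polarized Hodge structures on $h^\perp$. So $\Lambda_\QQ=\QQ h\oplus h^\perp$ carries a limit mixed Hodge structure \cite{PS}, with $F^2=\CC a_0$ and $F^1=a_0^\perp$, which depends only on $(N,a_0)$. In Deligne's splitting, $\bigoplus_jI^{0,j}$ is a line complementary to $F^1$. Let $\delta$ be a generator of this line. Then
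\[
N\delta=0,\qquad q(\delta,h)=0,\qquad q(\delta,a_0)\ne0.
\]

Put $s(t):=q(a,h)/q(h)\in tR$. By Hensel's lemma there is a unique $r_1\in tR$ for which
\[
a^{\rm pol}:=a-s(t)\,h+r_1\delta
\]
is isotropic. This vector is orthogonal to $h$ and has constant term $a_0$. By Proposition \ref{prop:pol}, the pair $(N,\bar K a^{\rm pol})$ is the period of a marked projective variety of type $\gm$ with a line bundle of class $h$. Let $\kx$ be the Poisson model given by Proposition \ref{prop:Poisson}, for the vector $a^{\rm pol}$.

Realize the completion of $\kx$ by a family $\ky\to B$. By Proposition \ref{prop:real} we can at the same time realize a projective embedding, the extension of the line bundle (as a difference of very ample ones), and the Poisson structure. The Jacobi identity holds after refinement, by the uniqueness statement there. Comparing with a semistable realization, we may assume that
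\[
[\sigma_b]=e^{zN}\mathbf a(b),\qquad\gamma(\mathbf a)=a^{\rm pol},
\]
with $\mathbf a$ holomorphic on $B$.

The class $h$ comes from $H^2(X_0,\QQ)$, by Proposition \ref{prop:Poisson} ii). We claim that $\delta$ comes from a class in $H^2(X_0,\CC)$ with non-zero image in $H^2(X_0,\ko)$. By (D3), the subspace $\bigoplus_jI^{0,j}$ of $H^2(X_0,\CC)$ is a line which generates $R^2f_*\ko_\ky$. In particular its image in $\Lambda_\CC$ is non-zero. The restriction of $\ky$ to the disc $u=0$ is a projective degeneration whose limit mixed Hodge structure is the one defined by $(N,a_0)$. The specialization map $H^2(X_0,\QQ)\to\Lambda_\QQ$ is a morphism of mixed Hodge structures \cite{PS}, so it respects Deligne's splittings. The image of the line is therefore $\CC\delta$, which proves the claim.

Now apply Proposition \ref{prop:flow}, and restrict the resulting family to the arc $(\gamma,s(t))$ in $B\times(\CC,0)$. This gives a formal deformation of $X_0$. Its general fibre $X$ is a rigid hyperk\"ahler manifold, by (D3) and Corollary \ref{cor:transfer}. The marking extends from $s=0$. By Lemmas \ref{lem:tame} and \ref{lem:prop}, all K\"ahler fibres of the extended family lie in $\gm$, so $X$ has type $\gm$.

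The monodromy is unchanged, and $h,\delta\in\ker(N)$. By \eqref{eq:flow} and Remark \ref{rem:compute}, the line $\ell_X$ is spanned by $a^{\rm pol}+s(t)h-r_2\delta$ for some $r_2\in tR$. Both $r_1$ and $r_2$ are roots of the polynomial
\[
r\longmapsto q\bigl(a^{\rm pol}+s(t)h-r\delta\bigr),
\]
whose linear coefficient $-2q(a^{\rm pol},\delta)$ is a unit. Hence $r_1=r_2$, and $\ell_X=\ell$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:good}]
Part ii) follows from Theorem \ref{thm:main} ii) and the construction just given.

For i), a realization of a smooth formal deformation has trivial monodromy, and $N_X$ is a bimeromorphic invariant. Conversely, assume $N_X=0$. By (P1), $[a_0]$ is the period of a marked manifold $X_0$ in the component given by the type of $X$. It is projective by (P2) and (H3). By the local Torelli theorem, $[a]$ defines a formal deformation of $X_0$. Its general fibre has the same type and period as $X$, and Theorem \ref{thm:main} ii) applies.
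\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:K3}]
The moduli space of marked complex K3 surfaces has two components. They are exchanged by $-\mathrm{id}$, which acts trivially on $\kd_\Lambda$. Bimeromorphic complex K3 surfaces are isomorphic. The first assertion thus follows from Theorem \ref{thm:main} and Remark \ref{rem:iso}.

If $N^2\ne0$, the limit mixed Hodge structure is of Hodge--Tate type. The image of $N^2$ is spanned by a primitive isotropic vector $\delta\in\Lambda$ with $q(\delta,a_0)\ne0$, and $N$ is zero on $\delta$ and on $\delta^\perp/\delta$. The group $\mathrm O(\Lambda)$ acts transitively on primitive isotropic vectors. So we may fix $\delta$ and write $\Lambda=(\ZZ\delta\oplus\ZZ\delta')\oplus\Lambda'$, with $q(\delta')=0$ and $q(\delta,\delta')=1$. Then
\[
Ny=q(y,\delta)\lambda-q(y,\lambda)\delta,\qquad a=\delta'+w-\tfrac12q(w)\delta,
\]
for unique $\lambda\in\Lambda'_\QQ$ and $w\in\Lambda'\otimes\bar R$, after rescaling $a$. Multiplication by $e^{zN}$ replaces $w$ by $w+z\lambda$. Put
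\[
x:=t^\lambda\exp(2\pi iw)\in\Lambda'\otimes\bar K^*.
\]
Condition (P1), together with $N^2\neq0$, says that $q(\lambda)>0$. Condition (P2) says that some $h\in\Lambda'$ with $q(h)>0$ satisfies $q(h,\lambda)=0$ and $q(h,w(0))\in\ZZ$, that is, $x^h\in1+\mathfrak m$. The stabilizer of $\delta$ is $\Lambda'\rtimes\mathrm O(\Lambda')$, where $\Lambda'$ acts on $w$ by translations. The orbits of $\Lambda'$ are exactly the fibres of the surjective map $(\lambda,w)\mapsto x$.
\end{proof}

\appendix

\section{Hyperk\"ahler manifolds and degenerations}

Here we state the known results used in the paper.

\subsection{Complex hyperk\"ahler manifolds}
A hyperk\"ahler manifold is a simply connected compact K\"ahler manifold whose space of holomorphic two-forms is spanned by a symplectic form. Let $\gm$ be a connected component of the moduli space of $\Lambda$-marked ones. The period domain is $\{[\sigma]\in\PP(\Lambda_\CC)\mid q(\sigma)=0,\ q(\sigma,\bar\sigma)>0\}$.

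\smallskip
(H1) $\;$ In the definition, simple connectedness can be replaced by $H^1(\ko)=0$ \cite{Sch}. The Fujiki relation $\int\alpha^{2n}=c\,q(\alpha)^n$ holds for all $\alpha\in H^2$, with a constant $c>0$ (see \cite{Huy}).

(H2) $\;$ The period map from $\gm$ to the period domain is a surjective local isomorphism. Two marked manifolds in $\gm$ with the same period are bimeromorphic. They are isomorphic as marked manifolds if they have a K\"ahler class in common, or if they have no non-zero integral $(1,1)$-class. A bimeromorphic map of hyperk\"ahler manifolds induces a Hodge isometry on $H^2$, which determines the map up to finitely many choices. Markings that correspond under this isometry lie in the same component. See \cite{Huy,Ver,Mar}.

(H3) $\;$ A hyperk\"ahler manifold with an integral $(1,1)$-class of positive square is projective \cite{Huy}. A real $(1,1)$-class is K\"ahler if it has positive square, pairs positively with a K\"ahler class, and has positive degree on all rational curves \cite{Bou}.

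(H4) $\;$ Let $H\in\Lambda$ be primitive and ample on some member of $\gm$. The periods of all such members lie in one connected component $\Omega_H$ of the intersection of the period domain with $H^\perp$. The stabilizer $\Gamma\subset\mathrm O(\Lambda)$ of $\gm$ and $H$ is arithmetic. The period map identifies the coarse moduli space $M$ of the corresponding polarized varieties with a Zariski open subset of $\Omega_H/\Gamma$. See \cite{Mar,Ver}.

\subsection{Deformations and models}\

\smallskip
(D1) $\;$ A compact complex space $X_0$ has a versal deformation over a germ $\Def(X_0)$. Every deformation over a germ $S'$ is induced from it. Moreover, a classifying map and an isomorphism given over a closed subgerm of $S'$ extend to $S'$ \cite{Gra,Fl1}.

(D2) $\;$ Let $\ky,\ky'$ be flat and proper over a complex space. The functor of morphisms from base changes of $\ky$ to those of $\ky'$ is represented by a complex space \cite{Pou}. So is the functor of homomorphisms between base changes of coherent sheaves $F,G$ on $\ky$, if $G$ is flat \cite{Fl2}.

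(D3) $\;$ A projective semi-log canonical variety $X_0$, for instance one with simple normal crossings, has Du Bois singularities \cite{KK}. Hence $H^i(X_0,\CC)\to H^i(X_0,\ko)$ is surjective for all $i$, with kernel $F^1$. By cohomology and base change, for every flat proper deformation $f$ of $X_0$ over a germ, the sheaves $R^if_*\ko$ are free, commute with base change, and are generated by the image of $H^i(X_0,\CC)$.

(D4) $\;$ After ramifying, a formal deformation with smooth general fibre is dominated, through a projective morphism which is an isomorphism on general fibres, by a \emph{semistable} one. This means a regular one whose special fibre is a reduced divisor with simple normal crossings \cite{Tem,KKMS}.

After ramifying, a smooth projective $K$-variety with trivial canonical bundle extends to a normal projective $R$-scheme $\kx$ with reduced special fibre $X_0$, such that $(\kx,X_0)$ is log canonical and $K_\kx\sim_\QQ0$ \cite{KNX}. Then $\kx$ is klt, and a small projective modification makes it $\QQ$-factorial \cite{LM}. This modification changes neither the general fibre nor the listed properties. By adjunction, $X_0$ is semi-log canonical.

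\end{document}
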